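\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
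\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Isomorphism classes of rings of integers]{On the isomorphism classes of rings of integers\\ in supersolvable extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $G$ be a finite supersolvable group, for example a $p$-group. We prove that an $\cO_KG$-module which is stably isomorphic to the ring of integers of one $G$-extension of $K$ is isomorphic to the ring of integers of infinitely many such extensions. In the tame case, the class in the locally free class group is therefore the only obstruction to being a ring of integers. We deduce that every stably free module of rank one is the ring of integers of a tame Galois algebra, for every finite group without a binary octahedral quotient. The proof combines a local-global principle for embedding problems with measure rigidity on definite quaternion algebras.
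\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $K$ and a finite group $G$. The basic problem of additive Galois module theory is to determine which $\cO_KG$-modules occur as the ring of integers $\cO_L$ of a Galois extension $L/K$ with group $G$. In the tame case $\cO_L$ is locally free, and the general theorems of the subject concern its class $[\cO_L]$ in $\Cl(\cO_KG)$. This is so for the theorem of M. J. Taylor \cite{Taylor}, for the descriptions of the set $R(\cO_KG)$ of realizable classes by L. R. McCulloh \cite{McCulloh} and by A. Agboola and McCulloh \cite{AM}, and for the work of C. Tsang \cite{Tsang} comparing $\cO_L$ with the inverse different and its square root.

The class $[\cO_L]$ records $\cO_L$ only up to stable isomorphism. Nothing is lost when $G$ is abelian, or more generally when no simple factor of $KG$ is a totally definite quaternion algebra \cite[Section 51]{CR}. Otherwise, a single class may contain many isomorphism types \cite{Swan}, and reduced norms cannot tell them apart. Thus the following questions remain even when $R(\cO_KG)$ is known.

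\begin{question}\label{Q1}
Is every stably free $\cO_KG$-module of rank one the ring of integers of a tame $G$-extension of $K$? In particular, does some $G$-extension of $K$ have a normal integral basis?
\end{question}

\begin{question}\label{Q2}
If a module is stably isomorphic to the ring of integers of a $G$-extension of $K$, is it isomorphic to such a ring of integers?
\end{question}

For $K=\bQ$, J. Cougnard found a stably free but non-free ring of integers for the quaternion group $Q_{32}$ in \cite{C1}, and he answered Question~\ref{Q1} affirmatively for $Q_8\times C_2$ in \cite{C2}. He used R. G. Swan's explicit classification of the modules. When cancellation fails, we know of no published result beyond such computations for individual groups.

We shall answer both questions affirmatively for all supersolvable groups over all number fields, without any assumption on ramification in Question~\ref{Q2}.

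\subsection{Basic set-up and notation}
Put $n=|G|$ and $\Omega=\Gal(K^c/K)$, and write $\Omega_M$ for the subgroup fixing a field $M$. For each place $v$, an embedding $K^c\to K_v^c$ gives a decomposition group $\Omega_v\subset\Omega$; the choice of embedding will be immaterial. Let $\mu$ be the group of all roots of unity, with a compatible system of generators $\zeta_k$ of the subgroups $\mu_k$. We say that $v$ \emph{splits in $M$} if it splits completely.

Every Galois $G$-algebra over $K$ comes from some $\rho\in\Hom(\Omega,G)$. Resolvends \cite{McCulloh,AM} identify this algebra and its ring of integers, as left modules, with
\[ L_\rho=\{r\in K^cG:\omega(r)=r\rho(\omega)\text{ for all }\omega\in\Omega\}\quad\text{and}\quad \cO_\rho=L_\rho\cap\cO_{K^c}G.\]
The algebra is a field exactly when $\rho$ is surjective.

For a semisimple $K$-algebra $A$, let $J(A)$ be its idele group, $J_f(A)$ the group of finite ideles, and $J_f^1(A)$ the subgroup on which the reduced norm $\Nrd$ is trivial. A \emph{definite algebra} is a totally definite quaternion algebra.

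\subsection{Statements of the main theorems}

\begin{thm}\label{main}
Suppose that $G$ is supersolvable. Let $L$ be a Galois $G$-algebra over $K$, let $S$ be a finite set of places, and let $X$ be an $\cO_KG$-lattice such that
\begin{equation}\label{stable} X\oplus\cO_L\simeq\cO_L\oplus\cO_L.\end{equation}
Then there are infinitely many Galois field extensions $L'/K$ with group $G$ such that:
\begin{enumerate}[(a)]
\item $\cO_{L'}\simeq X$ as $\cO_KG$-modules;
\item $L'\otimes K_v\simeq L\otimes K_v$ as $G$-algebras for all $v\in S$;
\item $L'/K$ is tame at every prime at which $L/K$ is tame.
\end{enumerate}
\end{thm}

For tame $L$, condition (\ref{stable}) says that $X$ is locally free of rank one and $[X]=[\cO_L]$, because cancellation holds in rank two. Hence, for supersolvable $G$, a locally free module $X$ of rank one is the ring of integers of a tame $G$-extension if and only if $[X]\in R(\cO_KG)$.

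For Question~\ref{Q1} we can allow many more groups.

\begin{thm}\label{free}
Let $X$ be a stably free $\cO_KG$-module of rank one.
\begin{enumerate}[(a)]
\item If $G$ is solvable and has no binary tetrahedral or binary octahedral quotient, then $X\simeq\cO_L$ for infinitely many tame Galois field extensions $L/K$ with group $G$.
\item If $G$ is any finite group with no binary octahedral quotient, then $X\simeq\cO_L$ for some tame Galois $G$-algebra $L$ over $K$.
\end{enumerate}
\end{thm}

\begin{example}
Let $G$ be any finite $2$-group. Apply Theorem~\ref{main} to the split algebra over $\bQ$, with $S=\{\infty\}$. We obtain infinitely many totally real fields with group $G$ which have a normal integral basis. Every other stably free $\bZ G$-module of rank one also occurs for infinitely many totally real fields.
\end{example}

To prove Theorem~\ref{main}, we twist $\rho$ by cocycles with values in the terms of a chief series of $G$. Sections~\ref{embedding} and~\ref{twists} produce twists with prescribed reduced norm. When a quaternionic character splits on a normal subgroup, such twists move the lattice along the orbit of a torus. We have no control over which orbit this is. However, we can force the torus to split at many primes, and Section~\ref{quaternion} shows that then every orbit meets every ideal class of the right norm. The induction is carried out in Section~\ref{proofs}.

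The proof gives no bound on discriminants. It also leaves Question~\ref{Q2} open for general solvable groups. One obstacle is that the binary tetrahedral and octahedral groups have no non-central abelian normal subgroup, and so provide no torus.

\section{Embedding problems with restricted ramification}\label{embedding}

Let $\Gamma\to\Delta$ be a surjection of finite groups with kernel $N$. Given a homomorphism $\Omega\to\Delta$, put $\cE=\Gamma\times_\Delta\Omega$. A \emph{local section} at $v$ is a section $\sigma_v$ of $\cE\to\Omega$ over $\Omega_v$. It is \emph{unramified} if the induced map to $\Gamma$ kills inertia. For $\beta\in H^2(\cE,\mu)$, let $\beta(\sigma_v)\in\bQ/\bZ$ be the invariant of
\[\sigma_v^*\beta\in H^2(\Omega_v,\mu)=\Br(K_v).\]
It depends only on the $N$-conjugacy class of $\sigma_v$. For almost all $v$, it vanishes for every unramified $\sigma_v$. A family $\sigma=(\sigma_v)$, unramified almost everywhere, is \emph{orthogonal} to $\beta$ if $\sum_v\beta(\sigma_v)=0$.

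For a finite Galois extension $M/K$, let $B_M(\cE)$ be the group of those $\beta$ which vanish on all local sections at almost all places that split in $M$.

\begin{thm}\label{lift}
Suppose that there is a chain $N=N_0\supset\dots\supset N_l$ of normal subgroups of $\Gamma$, with successive indices prime, such that $N_l$ is central in $N$ and $H^2(K,N_l)$ satisfies the Hasse principle. Let $\sigma$ be orthogonal to $B_M(\cE)$ and unramified outside a finite set $S$ containing the archimedean places. Then $\cE\to\Omega$ has a section which is $N$-conjugate to $\sigma_v$ at each $v\in S$, and which is ramified outside $S$ only at places that split in $M$.
\end{thm}

Without the restriction on ramification, results of this type are due to Y. Harpaz and O. Wittenberg \cite{HW}. We follow their strategy of starting from the top cyclic quotient.

\subsection{Preliminaries}
The first lemma is a version of D. Harari's formal lemma \cite{Harari}. In it, $\cE$ may be any profinite group over $\Omega$.

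\begin{lem}\label{formal}
Let $B\subset H^2(\cE,\mu)$ be a finite group which vanishes on almost all members of a family $\sigma$. For each $v$, let $\Sigma_v$ be a set of local sections. Suppose that $\sigma$ is orthogonal to every $\beta\in B$ which vanishes on $\Sigma_v$ for almost all $v$. Then $\sigma$ can be made orthogonal to $B$ by replacing finitely many $\sigma_v$, outside any given finite set of places, by members of $\Sigma_v$.
\end{lem}
\begin{proof}
Consider the characters of $B$ which are given by evaluation at a member of $\Sigma_v$ for infinitely many $v$. By hypothesis and duality, the character $\beta\mapsto-\sum_v\beta(\sigma_v)$ is a sum of them. Realize the summands at distinct places where $B$ vanishes on $\sigma_v$.
\end{proof}

Let $C$ be a finite $\Omega$-module and put $C^*=\Hom(C,\mu)$. Cup product with the tautological cocycle maps $H^1(K,C^*)$ to $H^2(C\rtimes\Omega,\mu)$, and evaluation at local sections becomes the local Tate pairing. Let $Y_M(C)\subset H^1(K,C^*)$ consist of the classes which vanish at almost all places that split in $M$. This group is finite by Chebotarev's theorem.

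\begin{lem}\label{abelian}
Let $(a_v)\in\prod_vH^1(K_v,C)$ be orthogonal to $Y_M(C)$. Let $S$ be a finite set containing the archimedean places, the places dividing $|C|$, and those where $C$ or $a_v$ is ramified. Then some $a\in H^1(K,C)$ agrees with $(a_v)$ on $S$ and is ramified outside $S$ only at places that split in $M$.
\end{lem}
\begin{proof}
Let $Y\subset H^1(K,C^*)$ be the finite group of classes unramified outside $S$. By Lemma~\ref{formal} and local duality, we may make $(a_v)$ orthogonal to $Y$ by changing it on a finite set $T$ of places outside $S$ that split in $M$. By Poitou--Tate duality, there is then a global class which equals $a_v$ on $S$ and is unramified outside $S\cup T$.
\end{proof}

For a profinite group $\Pi$ over $\Delta$ and a discrete $\Pi$-module $U$, put
\[\cB(\Pi,U)=H^3(\Pi,\Gamma\times_\Delta\Pi;U)=\mathbb{H}^2(\Pi,\tau_{\geq1}R\Gamma(N,U)).\]
This relative cohomology group is functorial and lies in an exact sequence
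\begin{equation}\label{relative}
H^2(\Pi,U)\longrightarrow H^2(\Gamma\times_\Delta\Pi,U)\longrightarrow\cB(\Pi,U)\longrightarrow H^3(\Pi,U).
\end{equation}

\begin{lem}\label{inflate}
Put $k=|N|^2$. Suppose that $\Delta=\Gal(M/K)$ and $\mu_{k^2}\subset M$. Then the image of $B_M(\cE)$ in $\cB(\Omega,\mu)$ lies in the image of the finite group $\cB(\Delta,\mu_k)$.
\end{lem}
\begin{proof}
Let $\beta\in B_M(\cE)$. Since $k$ kills $\cB(\Omega,\mu)$, the image of $\beta$ lifts to $\cB(\Omega,\mu_k)$. Put $P=\tau_{\geq1}R\Gamma(N,\mu_k)$. The cone of $P\to R\Gamma(\Omega_M,P)$ has no cohomology below degree two, and in degree two its cohomology is $\Hom(\Omega_M,H^1(N,\mu_k))$. Hence
\[\cB(\Delta,\mu_k)\longrightarrow\cB(\Omega,\mu_k)\longrightarrow\Hom(\Omega_M,\Hom(N,\mu_k))^{\Delta}\]
is exact. We must show that the image $\gamma$ of our lift is zero.

On $N\times\Omega_M\subset\cE$, the class $\beta$ is the sum of the bilinear class $\gamma$, a class $\beta_N$ from $H^2(N,\mu_k)$, and a class from $\Br(M)$. Let $s\in N$. The restriction of $\beta_N$ to $\langle s\rangle$ dies in $H^2(\langle s\rangle,\mu_{k^2})$. At a large prime $v$ that splits in $M$, evaluate $\beta$ on a totally ramified homomorphism from $\Omega_v$ onto $\langle s\rangle$. Only $\gamma$ contributes, so local duality gives $\gamma(\Frob_v)(s)=1$. By Chebotarev's theorem, $\gamma=0$.
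\end{proof}

Since $B_M(\cE)$ increases with $M$, it follows that $B_M(\cE)$ is finite modulo $\Br(K)$ for every $M$.

\subsection{Proof of Theorem~\ref{lift}}
We may always enlarge $S$. Hence we may also replace $\Delta$ by a larger finite quotient of $\Omega$, and $\Gamma$ by the corresponding fiber product. We use induction on $l$. If $l=0$, then $\cE\simeq N\rtimes\Omega$ by the Hasse principle. The group $Y_M(N)$ maps into $B_M(\cE)$, so Lemma~\ref{abelian} applies.

Suppose that $l>0$, and let $p$ be the order of $C=N/N_1$. Over an extension of degree prime to $p$ we have $C\simeq\mu_p$. So $H^2(K,C)$ satisfies the Hasse principle, and $\cE/N_1\simeq C\rtimes\Omega$. Put $k=|N_1|^2$. We may assume that $\Delta=\Gal(M_1/K)$ with $M_1\supset M(\mu_{k^2})$, and that
\[\Delta_1:=\Gamma/N_1=C\rtimes\Delta.\]
Choose a character $\eta:\Omega\to\bZ_p^\times$ of order prime to $p$ such that $I=\bZ_p(1)\otimes\eta$ satisfies $I/pI\simeq C$. Put
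\[\Pi=I\rtimes\Omega,\qquad \cF=\Gamma\times_{\Delta_1}\Pi,\]
and define $\Pi_j$ and $\cF_j$ in the same way using $I_j=I/p^jI$.

\smallskip
\emph{Step 1: a finite group of obstructions.}
The group $I$ has cohomological dimension one, and $\Hom(I,\mu)=(\bQ_p/\bZ_p)\otimes\eta^{-1}$. For every number field, both $H^3(-,\mu)$ and $H^2(-,\bQ_p/\bZ_p)$ vanish; for the latter, due to Tate, see \cite[Section 6]{Serre}. Hence $H^3(\Pi,\mu)=0$. Form the groups $\cB$ with respect to $\Gamma\to\Delta_1$. By (\ref{relative}), for some $j$ there is a finite group $B\subset H^2(\cF_j,\mu)$ whose image in $\cB(\Pi_j,\mu)$ contains the image of $\cB(\Delta_1,\mu_k)$.

Choose $s\in\ker(\cF_j\to\Omega)$ mapping to a generator of $I_j$. Since $H^2(\langle s\rangle,\mu)=0$, there is a finite Galois extension $M_2\supset M_1(\mu_{|s|})$ of $K$ which splits $I_j$ and for which $B$ vanishes on $\langle s\rangle\times\Omega_{M_2}$. Let $B'\subset H^2(\cF_j,\mu)$ be the finite group generated by $B$ and $Y_{M_2}(I_j)$.

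\smallskip
\emph{Step 2: removing the obstructions.}
By Kummer theory, $H^1(K_v,I)\to H^1(K_v,C)$ is onto. So every local section of $\cE$ lifts to $\cF$. Lift $\sigma$ to a family $\tilde\sigma$ which is unramified almost everywhere. Let $\Sigma_v$ consist of all local sections of $\cF$ if $v$ splits in $M$, and of all lifts of unramified local sections of $\cE$ otherwise.

Suppose that $\beta\in H^2(\cF,\mu)$ vanishes on $\Sigma_v$ for almost all $v$. The kernel of $\cF\to\cE$ is $pI$, so there is an exact sequence
\[H^2(\cE,\mu)\longrightarrow H^2(\cF,\mu)\stackrel{\partial}{\longrightarrow}H^1(\cE,\Hom(pI,\mu)).\]
Changing a lift of a local section $\tau_v$ of $\cE$ by $x\in H^1(K_v,pI)$ changes the value of $\beta$ by the Tate pairing of $x$ with $\tau_v^*\partial\beta$, up to sign. Hence $\tau_v^*\partial\beta=0$ for all unramified $\tau_v$ at almost all $v$. In any finite quotient of $\cE$, the elements $\tau_v(\Frob_v)$ meet every conjugacy class. So $\partial\beta$ vanishes on the kernel of $\eta$, where it is a homomorphism. This kernel has index prime to $p$, whence $\partial\beta=0$. Thus $\beta$ is inflated from a class on $\cE$. That class lies in $B_M(\cE)$, so $\tilde\sigma$ is orthogonal to $\beta$.

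By Lemma~\ref{formal}, we may change $\tilde\sigma$ outside $S$, within the sets $\Sigma_v$, to make it orthogonal to $B'$. Project $\tilde\sigma$ to $\cF_j$. At one further large prime that splits in $M_2$, replace it by the unramified section given by $\Frob_v\mapsto s$. This preserves orthogonality.

\smallskip
\emph{Step 3: passing to $N_1$.}
Let $S'\supset S$ be a finite set containing all places at which a change was made. Take it so large that Lemma~\ref{abelian} applies to the image of $\tilde\sigma$ in $\prod_vH^1(K_v,I_j)$, that $M_2/K$ is unramified outside $S'$, and that $B$ vanishes on unramified sections outside $S'$. We obtain a cocycle $a:\Omega\to I_j$ with the given classes on $S'$, ramified outside $S'$ only at places that split in $M_2$.

The resulting map $\Omega\to\Pi_j\to\Delta_1$ is onto because of the last prime chosen in Step 2. Let $M_a\supset M_1$ be the field which it cuts out, and put $\cE_a=\Gamma\times_{\Delta_1}\Omega\subset\cF_j$. We define local sections of $\cE_a$ as follows. On $S'$, take suitable conjugates of $\tilde\sigma_v$. At the other places where $a$ is ramified, lift $a$ to a homomorphism $\Omega_v\to\langle s\rangle$, which is possible because $\mu_{|s|}\subset K_v$. Elsewhere, take unramified sections.

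This family is orthogonal to $B$. By Lemma~\ref{inflate} and the choice of $B$, every class in $B_{M_a}(\cE_a)$ is the sum of a class from $B$ and a class from $\Br(K)$. So the induction hypothesis applies to $\cE_a$ and $M_a$, with $S'$ enlarged by the places where $a$ is ramified. The section which it provides has all the required properties.\qed

\section{Twisting rings of integers}\label{twists}

\subsection{Twists and their ideles}
Let $\rho\in\Hom(\Omega,G)$, and let $N$ be a subgroup of $G$ normalized by $\rho(\Omega)$. Let $\Omega$ act on $K^cN$ by
\[\omega*x=\rho(\omega)\,\omega(x)\,\rho(\omega)^{-1}.\]
The invariants form a semisimple $K$-algebra $A=A(N,\rho)$, which acts on $L_\rho$ from the right. Since $L_\rho=KG\cdot r$ for some $r\in(K^cG)^\times$, the algebra $A(G,\rho)=r^{-1}KG\,r$ is the full endomorphism algebra of $L_\rho$.

From now on, $S$ is a finite set containing the archimedean places, the primes dividing $n$, and the primes at which $\rho$ is ramified. For $v\notin S$, fix a uniformizer $\pi_v$, compatible roots of it, and an element $\tau_v$ of inertia with $\tau_v(\pi_v^{1/n})=\zeta_n\pi_v^{1/n}$. Let $\cO_v^{\nr}$ be the ring of integers of the maximal unramified extension of $K_v$.

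We use the Stickelberger pairing of \cite{McCulloh,AM}. If $s$ has eigenvalues $\zeta_n^{a_i}$, with $0\leq a_i<n$, in a representation with character $\chi$, then $\langle\chi,s\rangle=\sum_ia_i/n$. Put
\[\pi_v^{\langle s\rangle}=\sum_\theta\pi_v^{\langle\theta,s\rangle}e_\theta,\]
where $\theta$ runs over the linear characters of $\langle s\rangle$ and $e_\theta$ is the associated idempotent.

\begin{definition}
An \emph{$(N,S)$-twist} of $\rho$ consists of a cocycle $z:\Omega\to N$ for the action $*$, together with solutions $h\in(K^cN)^\times$ and $h_v\in(K_v^cN)^\times$ of
\begin{equation}\label{h90}\omega*x=x\,z(\omega)\end{equation}
for $\omega\in\Omega$ and $\omega\in\Omega_v$ respectively, such that
\[h_v\in N\ \text{ for }v\in S,\qquad h_v\in(\cO_v^{\nr}N)^\times\,\pi_v^{\langle z(\tau_v)\rangle}\ \text{ for }v\notin S.\]
Its \emph{result} is the homomorphism $\rho'=z\rho$, and its \emph{idele} is $y=(h_vh^{-1})_v\in J(A)$.
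\end{definition}

Note that $\rho'$ is conjugate to $\rho$ on $\Omega_v$ for $v\in S$, and is tame outside $S$. If $S'\supset S$, then an $(N,S')$-twist is also an $(N,S)$-twist.

\begin{lem}\label{idele}
Every cocycle $z$ which is a coboundary at all $v\in S$ underlies an $(N,S)$-twist. For any twist, $\cO_{\rho'}$ is isomorphic to the lattice $\cO_\rho y\subset L_\rho$ with completions $\cO_{\rho,v}y_v$.
\end{lem}
\begin{proof}
The element $h$ exists by Hilbert's Theorem 90. Let $v\notin S$ and put $s=z(\tau_v)$. Multiplying on the right by the $e_\theta$, we see that the integral solutions of (\ref{h90}) for $\omega$ in inertia form the module $\cO_v^{\nr}N\cdot\pi_v^{\langle s\rangle}$. By unramified descent, it is generated by the integral solutions for $\Omega_v$. These form a lattice of rank one over the maximal order $(\cO_v^{\nr}N)^{\Omega_v}$, which is therefore free. Any generator serves as $h_v$. The same computation with $G$ in place of $N$ gives $\cO_{\rho',v}=\cO_{\rho,v}h_v$, and this equality is clear for finite $v\in S$. Hence $\cO_{\rho'}h^{-1}=\cO_\rho y$.
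\end{proof}

We have $A(N,\rho')=h^{-1}Ah$, and there is an isomorphism
\[\iota:J(A(N,\rho'))\longrightarrow J(A),\qquad\iota(x)_v=h_vx_vh_v^{-1}.\]
Suppose that $(z',h',h_v')$ is an $(N',S')$-twist of $\rho'$ with idele $y'$, where $N'\subset N$ and $S'\supset S$. Then the \emph{composite} $(z'z,hh',h_vh_v')$ is an $(N,S)$-twist of $\rho$, with idele $\iota(y')y$. We shall also use that
\begin{equation}\label{global}\iota(\gamma)y=y\cdot h\gamma h^{-1}\in yA^\times\quad\text{for }\gamma\in A(N,\rho')^\times.\end{equation}

\subsection{Prescribing the reduced norm}\label{norms}
Let $Z$ be the center of $A$, and let $\bT$ be the $K$-torus of units of $Z$. Its character group is the group of virtual characters of $N$. It splits over the field $K_1$ obtained by adjoining $\zeta_n$ to the fixed field of $\ker\rho$. For $s\in N$, define a cocharacter of $\bT$ by
\[\lambda_s(\chi)=n\langle\chi,s\rangle,\quad\text{so that}\quad \Nrd(s)=\lambda_s(\zeta_n)\ \text{ and }\ \Nrd(\pi_v^{\langle s\rangle})=\lambda_s(\pi_v^{1/n}).\]
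Let $\Lambda(N,\rho)\subset J(Z)$ be the subgroup generated by the norms $\Nm_{K_1/K}(\lambda_s(x))$, for $s\in N$ and $x\in J(K_1)$.

Let $W$ be an open subgroup of $J(Z)$ containing $Z^\times$, and let $m$ be the exponent of the finite group $J(Z)/W$. Enlarge $S$ so that $v\nmid m$ and $\bT(\cO_v)\subset W$ for $v\notin S$. By class field theory, there is a finite Galois extension $M\supset K_1(\zeta_{nm})$ of $K$ such that $\bT(K_v)\subset W$ whenever $v$ splits in $M$. Define the finite $\Omega$-group
\[\widetilde N=\{(x,t)\in N\times\bT(K^c):\Nrd(x)=t^m\},\]
which is a central extension of $N$ by $\bT[m]$.

Let $(z,z_{\bT})$ be a cocycle $\Omega_v\to\widetilde N$, where $v\notin S$. By Hilbert's Theorem 90, we have $z_{\bT}(\omega)=c_v^{-1}(\omega*c_v)$ for some $c_v\in\bT(K_v^c)$. We call the class of $\Nrd(h_v)c_v^{-m}\in\bT(K_v)$ in $J(Z)/W$ the \emph{local term}. It depends only on the cohomology class of the cocycle. It is trivial if $v$ splits in $M$. It is also trivial if the cocycle is unramified, because $h_v$ and $c_v$ may then be taken to be units.

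\begin{lem}\label{product}
Let $(z,z_{\bT}):\Omega\to\widetilde N$ be a cocycle which is a coboundary at all $v\in S$. Then $z$ underlies an $(N,S)$-twist for which the class of $\Nrd(y)$ in $J(Z)/W$ is the product of the local terms.
\end{lem}
\begin{proof}
For $v\in S$, choose $(h_v,c_v)\in\widetilde N$ trivializing the cocycle, so that $\Nrd(h_v)c_v^{-m}=1$. Choose $c\in\bT(K^c)$ trivializing $z_{\bT}$. Then $\Nrd(h)\in c^mZ^\times$, and $(c_v/c)^m\in\bT(K_v)^m\subset W$ for every $v$. The claim follows.
\end{proof}

When $v\notin S$ splits in $K_1$, let $\kappa_{v,s}:\Omega_v\to\langle s\rangle$ be the homomorphism for which $\pi_v^{\langle s\rangle}$ solves (\ref{h90}).

\begin{prop}\label{prescribe}
Suppose that $G$ is supersolvable and that $N$ is normal in $G$. Then there is a finite set $S^*\supset S$ with the following property. Let $\xi\in\Lambda(N,\rho)$, and let $T$ be a finite set of primes outside $S^*$. For $v\in T$, let $z_v$ be a local cocycle which is either unramified, or of the form $\kappa_{v,s}$ with $v$ split in $M$. Then there is an $(N,S)$-twist such that $\Nrd(y)\in\xi W$ and $z$ is cohomologous to $z_v$ at each $v\in T$.
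\end{prop}
\begin{proof}
Put $\cE=\widetilde N\rtimes\Omega$. The group $H^2(K,\bT[m])=\Br(Z)[m]$ satisfies the Hasse principle. So a chief series of $G$ through $N$ gives a chain as in Theorem~\ref{lift}. By Lemma~\ref{inflate}, we have $B_M(\cE)=\Br(K)\oplus B$, where the group $B$ of classes vanishing on the trivial section is finite. Choose $S^*$ so that, outside it, $B$ vanishes on unramified sections and on all sections at places that split in $M$.

For $s\in N$, there is an $\Omega_{K_1}$-equivariant homomorphism
\[\tilde s:\mu_{nm}\longrightarrow\widetilde N,\qquad\zeta_{nm}\mapsto(s,\lambda_s(\zeta_{nm})).\]
For $v$ split in $K_1$ and $i\in\bZ$, let $\tilde\kappa_{v,s}^{\,i}$ be the image under $\tilde s$ of the Kummer cocycle of $\pi_v^i$. For this cocycle we may take $c_v=\lambda_s(\pi_v^{i/nm})$. When $i=1$, it lifts $\kappa_{v,s}$, and its local term is trivial. When $i=-n$, we may take $h_v=1$, and its local term is $\lambda_s(\pi_v)$.

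The pullback of $\beta\in B$ to $\widehat\bZ(1)\rtimes\Omega_{K_1}$ along $\tilde s$ is the cup product of the tautological cocycle with a character of $\Omega_{K_1}$. So there are characters $\chi_{\beta,s}$ such that, for almost all $v$ split in $K_1$,
\begin{equation}\label{linear}\beta(\tilde\kappa_{v,s}^{\,i})=i\,\chi_{\beta,s}(\Frob_v).\end{equation}

Write $\xi$ as a product of elements $\Nm_{K_1/K}(\lambda_s(x))$. For each of them, take a finite quotient of the idele class group of $K_1$ through which all $\chi_{\beta,s}$ and the map $\Nm_{K_1/K}\circ\lambda_s$ modulo $W$ factor. Choose $n+1$ large primes of $K_1$, of degree one over $K$, with the same image as $x$ in this quotient. We may arrange that all the chosen primes lie over distinct primes $v\notin S^*\cup T$, and that they are induced by our embeddings. Prescribe $\tilde\kappa_{v,s}^{\,1}$ at $n$ of them and $\tilde\kappa_{v,s}^{-n}$ at the last one. By (\ref{linear}), the values of each $\beta\in B$ at these sections have sum zero. The product of all their local terms is $\xi$.

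At $v\in T$, prescribe an unramified lift of $z_v$, or the lift $\tilde\kappa_{v,s}^{\,1}$, as appropriate. Elsewhere, prescribe the trivial cocycle. This family is orthogonal to $B_M(\cE)$, and we conclude by Theorem~\ref{lift} and Lemma~\ref{product}.
\end{proof}

For an irreducible character $\psi$ of $N$, let $\delta_\psi$ be the cocharacter of $\bT$ which gives the multiplicity of $\psi$.

\begin{lem}\label{odd}
There is an integer $e\geq1$, depending only on $G$, with the following property. If $\psi$ is a linear character of $N$ fixed by the twisted action of $\Omega_v$, then
\[(\delta_\psi-\delta_{\bar\psi})(x)^e\in\Lambda(N,\rho)\quad\text{for all }x\in K_v^\times.\]
\end{lem}
\begin{proof}
The functions $f_a(x)=\{ax/d\}-\{-ax/d\}$ span the odd functions on $\bZ/d\bZ$. Indeed, suppose that $a$ has order $d'>2$. The Fourier transform of $f_a$ is supported on the non-zero multiples $ua$ of $a$, where it is proportional to $\cot(\pi u/d')$. As $a$ runs over the elements of order $d'$, these transforms span the odd functions on that set of elements, because $L(1,\theta)\neq0$ for odd Dirichlet characters $\theta$ modulo $d'$. The assertion follows by induction on $d'$.

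Now let $\chi$ be a virtual character killed by every $\lambda_s$. Applying the above to its restrictions to cyclic subgroups, we see that $\chi$ is real. So $\delta_\psi-\delta_{\bar\psi}$ kills $\chi$. Hence some positive multiple $\lambda$ of $\delta_\psi-\delta_{\bar\psi}$ lies in $\sum_s\bZ\lambda_s$. Taking the norm from one place of $K_1$ above $v$, we find that $\lambda(x)^{d}\in\Lambda(N,\rho)$, where $d$ is the local degree. This degree divides $n\varphi(n)$.
\end{proof}

\section{Ideal classes of definite quaternion algebras}\label{quaternion}

Let $D$ be a definite algebra with center $F$, and let $V=\prod_wV_w$ be a compact open subgroup of $J_f(D)$. For almost all $w$, we may identify $D_w$ with $M_2(F_w)$ so that $V_w=\GL_2(\cO_w)$. For such $w$, put $b_w=\diag(\pi_w,1)$, and let $H_w$ be the diagonal torus of $\SL_2(F_w)$.

\begin{lem}\label{hecke}
For almost all $w$, the following holds. For all $x,x'\in VJ_f^1(D)D^\times$, there exists $g\in\SL_2(\cO_w)$ with $b_wgb_w^{-1}x\in Vx'D^\times$.
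\end{lem}
\begin{proof}
For a function $f$ on the finite set $V\backslash J_f(D)/D^\times$, let $(T_wf)(x)$ be the average of $f(b_wgx)$ over $g\in\SL_2(\cO_w)$. Write the indicator function of the class of $x'$ as $f_0+f_1$, where $f_0$ is a positive multiple of the indicator function of $VJ_f^1(D)D^\times$ and $f_1$ is orthogonal to all functions of the reduced norm. By the Jacquet--Langlands correspondence and the bound towards the Ramanujan conjecture in \cite{GJ}, we have $T_wf_1\to0$ as $\Nm w\to\infty$. But $(T_wf_0)(b_w^{-1}x)=f_0(x)>0$ for all $w$.
\end{proof}

\begin{prop}\label{torus}
Let $e\geq1$, and let $\cP$ consist of almost all primes of $F$ of absolute degree one. Then there is a finite set $Q\subset\cP$ with the following property. For $w\in Q$, let $H_w'$ be any $V_w$-conjugate of $H_w$. Then, for all $x,x'\in VJ_f^1(D)D^\times$, there exists $t\in\prod_{w\in Q}H_w'$ with $t^ex\in Vx'D^\times$.
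\end{prop}

The principle that invariance under an adelic torus forces positive entropy is due to E. Lindenstrauss \cite{Lin1}, and it rests on an argument of J. Bourgain and Lindenstrauss \cite{BL}. See \cite{EL2} for an adelic classification theorem for forms of $\SL_2$. We prove the version needed here from the following case of a theorem of M. Einsiedler and Lindenstrauss \cite[Theorem 1.1]{EL1}; see also \cite[Theorem 2.4]{Lin2}.

\begin{thm}\label{rigid}
Let $p_1\neq p_2$ be rational primes which split in $F$ and above which $D$ is split. Put $\mathcal G=\prod_{w\mid p_1p_2}\SL_2(F_w)$ and $H=\prod_{w\mid p_1p_2}H_w$. Let $\Gamma_0\subset\mathcal G$ be an arithmetic lattice of the $\bQ$-group $\mathbf G=\mathrm{Res}_{F/\bQ}\SL_1(D)$. Consider an $H$-invariant ergodic probability measure on $\mathcal G/\Gamma_0$ for which some element of $H$ has positive entropy. If it is not supported on a periodic orbit of a proper reductive $\bQ$-subgroup of $\mathbf G$, then it is the Haar measure.
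\end{thm}

The last hypothesis follows from the others. Indeed, such a subgroup would have maximal rank, so over $\bQ^c$ its identity component would be a product of tori and full factors $\SL_2$. Since $\Gal(\bQ^c/\bQ)$ permutes the factors of $\mathbf G$ transitively, it would be a torus. The entropy would then be zero.

\subsection{Proof of Proposition~\ref{torus}}
We may assume that $V_w=\GL_2(\cO_w)$ for all $w\in\cP$. Let $D^1$ be the group of elements of reduced norm one. Put $U=V\cap J_f^1(D)$, and consider the compact space $\cX=J_f^1(D)/D^1$. After conjugating the tori by an element of $V$, we may assume that $x,x'\in J_f^1(D)$. Each $H_w'$ is conjugate to $H_w$ under $U$. So it suffices to find $Q$ such that every orbit of $\prod_{w\in Q}H_w^e$ in $\cX$ meets every $U$-orbit.

Suppose that there is no such $Q$. The $U$-orbits are open and finite in number. By compactness, one of them is disjoint from a non-empty closed set which is invariant under $H_w^e$ for all $w\in\cP$. These groups generate an abelian group, so this closed set carries a probability measure $\nu$ invariant under all of them. We shall show that the support of $\nu$ meets every $U$-orbit, which is a contradiction.

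For $w\in\cP$, put $a_w=\diag(\pi_w^e,\pi_w^{-e})$. Choose $p_1,p_2$ as in Theorem~\ref{rigid}, with all primes above them in $\cP$. Fix $w_1\mid p_1$ and put $a=a_{w_1}$. Shrink $U$ at $w_1$ so that $U$ and $aUa^{-1}$ lie in a compact open subgroup whose component at $w_1$ is torsion-free. This subgroup acts freely on $\cX$. Let $U_m$ consist of the elements of $U$ whose component at $w_1$ is diagonal modulo $w_1^m$.

\smallskip
\emph{Step 1: there exists $\delta>0$ such that $\nu(U_mx)\leq p_1^{-\delta m}$ for all $x\in\cX$ and all large $m$.}
Write $x=gD^1$, and put $Y=p_1^{m/(10e)}$ and $d=[F:\bQ]$. Consider the primes $q\in\cP\setminus\{w_1\}$ with $\Nm q\leq Y$. The sets $a_qU_mx$ all have the same measure, and we shall show that many of them are disjoint. If the sets for $q\neq q'$ meet, then there is $\gamma\in D^1$ with
\[g\gamma g^{-1}\in U_ma_{q'}^{-1}a_qU_m.\]
We call $\gamma$ a \emph{return} for $\{q,q'\}$. It determines this pair, as the set of primes of $\cP$ at which $g\gamma g^{-1}$ is not integral.

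Let $\gamma$ and $\gamma'$ be two returns. Then $\Nrd(\gamma\gamma'-\gamma'\gamma)$ lies in $w_1^{2m}\mathfrak b^{-2}$ for an integral ideal $\mathfrak b$ of norm at most $Y^{4e}$. It has absolute value at most $4$ at each real place. For large $m$ we have $p_1^{2m}Y^{-8e}>4^d$, so it is zero. Thus all returns commute with each other.

If there is no return for a pair of primes of norm at most $Y^{1/(50e)}$, then the bound follows from the prime ideal theorem. Otherwise, let $\gamma$ be such a return. Then all returns lie in the CM field $E=F(\gamma)$. The discriminant of $E/F$ divides $(qq')^{2e}(\mathrm{Trd}(\gamma)^2-4)$, so the absolute discriminant of $E$ satisfies $d_E\leq Y^{1/10}$ for large $m$.

Put $r=4/\log Y$. We have the standard inequality
\[-\frac{\zeta_E'}{\zeta_E}(1+r)\leq\frac12\log d_E+\frac1r+1;\]
see \cite[Section 2]{TZ}. Hence the sum of $(\log\Nm q)/(\Nm q)^{1+r}$ over the primes $q$ which split in $E$ is at most $\frac{3}{20}\log Y+\frac12$. The same sum over all $q\in\cP$ with $Y^{1/20}<\Nm q\leq Y$ is asymptotic to
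\[\frac{e^{-1/5}-e^{-4}}{4}\log Y>\frac15\log Y,\]
where in this display $e$ is the base of the natural logarithm. Each of its terms is at most $Y^{-1/20}\log Y$. So $\gg Y^{1/20}$ of our primes do not split in $E$.

A return for two such primes is an element of $E$ of relative norm one which is integral at all split primes. It is therefore a root of unity. The number of roots of unity in $E$ is bounded in terms of $d$. So, after discarding boundedly many primes, the sets $a_qU_mx$ with $q$ not split in $E$ are pairwise disjoint. This proves the bound.

\smallskip
\emph{Step 2: positive entropy.}
Suppose that $a^ix'=u_ia^ix$ with $u_i\in U$ for $|i|\leq m$. By freeness, $u_{i+1}=au_ia^{-1}$, and so $u_0\in U_m$. Thus every atom of the join of the translates by $a^i$, for $|i|\leq m$, of the partition into $U$-orbits lies in a set $U_mx$. By Step 1, this partition has positive entropy for $a$ and $\nu$.

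\smallskip
\emph{Step 3: rigidity.}
By strong approximation, the quotient of $\cX$ by $\prod_{w\nmid p_1p_2}U_w$ is a space $\mathcal G/\Gamma_0$ as in Theorem~\ref{rigid}. Our partition descends to it. So a set of positive measure of the $H^e$-ergodic components $\nu'$ of the image of $\nu$ have positive entropy for $a$. The average of such a $\nu'$ over the finite group $H/H^e$ is $H$-ergodic, and hence is the Haar measure. The Haar measure is $H^e$-ergodic by the Mautner phenomenon, so $\nu'$ is itself the Haar measure. Therefore the support of $\nu$ meets every $U$-orbit.\qed

\section{Realization of modules as rings of integers}\label{proofs}

Let $A$ be a semisimple $K$-algebra with center $Z$, and let $V$ be a compact open subgroup of $J_f(A)$. Let $W(V)\subset J(Z)$ be generated by $Z^\times$, by $\Nrd(V)$, and by the identity component of the archimedean part. By the Hasse--Schilling--Maass norm theorem, for $y\in J(A)$ we have
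\begin{equation}\label{HSM}\Nrd(y)\in W(V)\ \Longrightarrow\ y\in VJ_f^1(A)A^\times.\end{equation}
Here and below, an idele is replaced by its finite part when it is compared with finite ideles. If $A$ is simple and not definite, then strong approximation gives
\begin{equation}\label{SA}VJ_f^1(A)A^\times=VA^\times.\end{equation}

Let $\Phi$ be the set of irreducible characters of $G$ which belong to the definite factors of $KG$. They have degree two and trivial determinant. For $N$ normal in $G$, let $\Phi_N$ be the set of those restrictions $\phi|_N$, with $\phi\in\Phi$, which are irreducible. Let $D(N,\rho)$ be the corresponding direct factor of $A(N,\rho)$. Its simple factor belonging to $\phi|_N$ has center $K(\phi|_N)$. Over the totally real field $K(\phi)$, it becomes a definite factor of $A(G,\rho)\simeq KG$. So $D(N,\rho)$ is a product of definite algebras.

\begin{prop}\label{induction}
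Suppose that $G$ is supersolvable and that $N$ is normal in $G$. Let $\rho$, $S$ and $W$ be as in Section~\ref{twists}, and put $D=D(N,\rho)$. Let $V$ be a compact open subgroup of $J_f(D)$, and let $u\in J_f^1(D)$. Then there is an $(N,S)$-twist of $\rho$ whose idele $y$ satisfies
\[\Nrd(y)\in W\quad\text{and}\quad y_D\in VuD^\times.\]
\end{prop}
\begin{proof}
We use induction on $|N|$, for all $\rho$ simultaneously. The case $N=1$ is trivial. Otherwise, choose $N_1\subset N$ of prime index and normal in $G$. Shrink $V$ so that it is a product over simple factors and primes. Shrink $W$ so that its projection to the center of $D$ lies in $W(V)$. Let $M$ and $S^*$ be as in Subsection~\ref{norms}. We may assume that for $v\notin S^*$, the group $V_v$ is the unit group of the image of $(\cO_v^{\nr}N)^{\Omega_v}$ in $D_v$.

Call $\phi\in\Phi_N$, and its simple factor, \emph{new} if $\phi|_{N_1}$ is reducible, and \emph{old} otherwise. If $\phi$ is new, then $[N:N_1]=2$ and $\phi|_{N_1}=\psi+\bar\psi$. Here $\psi$ and $\bar\psi$ are distinct, they are interchanged by $N$, and either of them induces $\phi$.

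Two old characters with the same restriction differ by a linear character $\epsilon$ of $N/N_1$, and taking determinants gives $\epsilon^2=1$. So each member of $\Phi_{N_1}$ has one or two extensions in $\Phi_N$. We group the old factors into \emph{blocks} according to the $\Omega$-orbit of the restriction, and we call a block \emph{single} or \emph{double} according to the number of extensions.

\smallskip
\emph{Step 1: a preparatory twist by $N$.}
For each new factor, with center $F=K(\phi)$, choose $Q$ by Proposition~\ref{torus}, with $e$ as in Lemma~\ref{odd}. We may arrange that these sets lie above disjoint sets of primes of $K$ outside $S^*$. A prime $v$ below $Q$ splits in the abelian extension $F/K$. So $\Frob_v$ either fixes or interchanges $\psi$ and $\bar\psi$, and it does the same for all Galois conjugates of $\psi$. Multiplying $\rho(\Frob_v)$ by an element of $N\setminus N_1$ reverses the outcome. Choose an unramified cocycle $z_v$ after which $\Frob_v$ fixes these characters.

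For each double block, with characters $\phi$ and $\phi\epsilon$, choose $s\in N\setminus N_1$ which does not act as a scalar in $\phi$. This is possible because $\phi|_{N_1}$ is irreducible. Choose a further prime $v\notin S^*$ that splits in $M$, so large that Lemma~\ref{hecke} holds above it for the factors of this block. Put $z_v=\kappa_{v,s}$.

Apply Proposition~\ref{prescribe} with these local conditions and $\xi=1$. We obtain $\rho_1$, $y_1$ and $\iota_1$, with $\Nrd(y_1)\in W$. At the prime attached to a double block, we may take $h_v=\pi_v^{\langle s\rangle}$ after replacing $s$ by a conjugate. Let $S_1$ contain $S$ and the primes at which $\rho_1$ is ramified.

\smallskip
\emph{Step 2: the new factors.}
Let $Z_1$ be the center of $A(N_1,\rho_1)$. The image of $A(N_1,\rho_1)$ in a new factor of $D(N,\rho_1)$ is a quadratic extension $E$ of $F$. It is the factor of $Z_1$ belonging to $\psi$, and distinct new factors give distinct factors of $Z_1$.

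By Step 1, each $w\in Q$ splits in $E$. For the prime $v$ below $w$, we have $h_v\in(\cO_v^{\nr}N)^\times$. So $\iota_1$ carries the ring of integers of $E_w$ into the maximal order whose unit group is $V_w$. Hence it carries the norm-one group $E_w^1$ onto a $V_w$-conjugate of $H_w$. By (\ref{HSM}) and Proposition~\ref{torus}, there is $\xi\in J(Z_1)$, a product of $e$th powers of elements of the various $E_w^1$, such that
\[\iota_1(\xi)y_1\in VuD^\times\quad\text{on every new factor.}\]
By Lemma~\ref{odd}, we have $\xi\in\Lambda(N_1,\rho_1)$.

On $A(N_1,\rho_1)$, the reduced norm of $A(N,\rho_1)$ equals $r\circ\Nrd$, where $r:J(Z_1)\to J(Z)$ is dual to restriction of characters. We have $r(\xi)=1$, because $\psi$ and $\bar\psi$ are conjugate under $N$. Choose an open subgroup $W_1\supset Z_1^\times$ of $J(Z_1)$ such that $r(W_1)\subset W$, and such that its projection to each $J_f(E)$ lies in $(\iota_1^{-1}(V)\cap J_f(E))E^\times$.

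Consider any $(N_1,S_1)$-twist of $\rho_1$ whose idele $y'$ satisfies $\Nrd(y')\in\xi W_1$. Since $E$ is commutative, $y'$ and $\Nrd(y')$ have the same component in $J(E)$. By (\ref{global}), the idele of the composite twist therefore satisfies
\begin{equation}\label{new}\Nrd(\iota_1(y')y_1)\in W,\qquad\iota_1(y')y_1\in VuD^\times\ \text{ on every new factor.}\end{equation}
Proposition~\ref{prescribe} provides one such twist. Let $\rho_2$, $y_2$ and $\iota_2$ belong to the composite twist of $\rho$.

\smallskip
\emph{Step 3: the old factors.}
Put $D_1=D(N_1,\rho_2)$. Its simple factors correspond to the blocks. We claim that some $u_1\in J_f^1(D_1)$ satisfies
\begin{equation}\label{old}\iota_2(u_1)y_2\in VuD^\times\quad\text{on every old factor.}\end{equation}
By (\ref{HSM}), we have $(y_2)_D\in VJ_f^1(D)D^\times$. On a single block, $\iota_2$ is an isomorphism between the groups $J_f^1$, so the claim is clear there.

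Consider a double block, with its prime $v$ and element $s$. Realize $\phi$ by a representation $\varphi:N\to\GL_2(\cO_v)$ in which $\varphi(s)=\diag(\zeta_n^{n\alpha},\zeta_n^{-n\alpha})$, with $0<\alpha<1/2$. Then
\[\varphi(\pi_v^{\langle s\rangle})=\diag(\pi_v^{\alpha},\pi_v^{1-\alpha}),\qquad(\varphi\epsilon)(\pi_v^{\langle s\rangle})=\diag(\pi_v^{\alpha+1/2},\pi_v^{1/2-\alpha}).\]
The ratio of these matrices is a scalar multiple of $b=\diag(\pi_v,1)$. Let $w$ and $w'$ be the primes of the center of the block which correspond to $\varphi$ and $\varphi\epsilon$. These two representations agree on $N_1$. It follows that $\iota_2(J_f^1(D_1))$ contains, for every $g\in\SL_2(\cO_v)$, the idele with components
\[g\ \text{ at }w,\qquad bgb^{-1}\ \text{ at }w',\qquad 1\ \text{ elsewhere.}\]
Its component at $w$ lies in $V$. If the block is a simple algebra, then the claim follows from Lemma~\ref{hecke} at $w'$. Otherwise, the block has two simple factors, and $J_f^1(D_1)$ maps onto the group $J_f^1$ of each. We first achieve (\ref{old}) on the factor containing $w$. Lemma~\ref{hecke} at $w'$ then corrects the other factor without disturbing the first. This proves the claim.

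Finally, apply the induction hypothesis to $N_1$, $\rho_2$, $W_1$ and $u_1$. Use a set of places containing $S_1$, and a compact open subgroup which $\iota_2$ maps into $V$. By (\ref{global}) and (\ref{old}), the composite twist of $\rho$ has the required property on the old factors. The last two twists together form an $(N_1,S_1)$-twist of $\rho_1$ with reduced norm in $\xi W_1$. So (\ref{new}) gives the remaining assertions.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Write $L=L_\rho$, put $A=A(G,\rho)$, and enlarge $S$ as in Section~\ref{twists}. Let $\mathfrak E\subset A$ be the endomorphism ring of $\cO_\rho$. Choose a compact open subgroup $V\subset\prod_v\mathfrak E_v^\times$ which is a product over the simple factors of $A$.

By (\ref{stable}) and the Krull--Schmidt theorem over the completions, we have $X\simeq\cO_\rho x$ for some $x\in J_f(A)$. Moreover,
\[\diag(x,1)\in\prod_v\GL_2(\mathfrak E_v)\cdot\GL_2(A).\]
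The rings $\mathfrak E_v$ and $A$ are semilocal, so $\GL_2$ and $\GL_1$ have the same reduced norms over them. Hence $X\simeq\cO_\rho u$ for some $u\in J_f^1(A)$.

Apply Proposition~\ref{induction} with $N=G$, with $W=W(V)$, and with the definite components of $V$ and $u$. The resulting idele $y$ lies in $VuA^\times$ on the definite factors. By (\ref{HSM}) and (\ref{SA}), the same holds on the other factors. By Lemma~\ref{idele}, the result $\rho'$ satisfies
\[\cO_{\rho'}\simeq\cO_\rho y\simeq\cO_\rho u\simeq X.\]
Properties (b) and (c) hold for every $(G,S)$-twist.

To obtain fields, we precede this construction by a twist from Proposition~\ref{prescribe}, with $N=G$, $\xi=1$ and $W=W(V)$. For each $s\in G$, we prescribe $\kappa_{v,s}$ at some prime $v$. By (\ref{HSM}), the module $X$ is still obtained from the new ring of integers by an idele of reduced norm one. Add the new ramified primes to $S$ and proceed as above. The image of the final homomorphism meets every conjugacy class of $G$, so it is all of $G$. The prescribed primes may be arbitrarily large, so infinitely many fields arise. (For $G=1$, the words ``infinitely many'' are of course to be omitted.)\qed

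\subsection{Proof of Theorem~\ref{free}}
Let $\Phi^*\supset\Phi$ be the set of all irreducible characters of $G$ of degree two and trivial determinant. Let $R$ be the intersection of their kernels. The image of $G$ under each of the corresponding representations is dicyclic, binary tetrahedral, binary octahedral, or $\SL_2(\mathbb F_5)$.

\begin{lem}\label{subgroup}
Let $H$ be a supersolvable subgroup of $G$ on which the characters in $\Phi^*$ remain irreducible and distinct. Then $X\simeq\cO_\rho$ for some tame $\rho:\Omega\to G$ with image $H$.
\end{lem}
\begin{proof}
Write $X\simeq\cO_KG\cdot u$ with $u\in J_f^1(KG)$. By (\ref{SA}), the isomorphism class of this module depends only on the definite components of $u$. By hypothesis, $KH$ maps onto the product of the definite factors of $KG$. So we may take $u\in J_f^1(KH)$. Then $X$ is induced from the stably free module $\cO_KH\cdot u$. Apply Theorem~\ref{main} to the split $H$-algebra, and induce.
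\end{proof}

We shall use Huppert's theorem that a finite group is supersolvable if its quotient by its Frattini subgroup is.

\begin{proof}[Proof of Theorem~\ref{free} (b)]
It suffices to find a subgroup of $G/R$ as in Lemma~\ref{subgroup}, because a minimal subgroup of $G$ mapping onto it is again supersolvable. So we may assume that $R=1$.

Among the representations with image $\SL_2(\mathbb F_5)$, choose one for each kernel of the associated map to $A_5$. They define a surjection $G\to\SL_2(\mathbb F_5)^m$, with kernel $G_1$ say. The last term of the derived series of $G$ is a perfect central extension of $A_5^m$ which maps onto the universal one. It therefore maps isomorphically onto $\SL_2(\mathbb F_5)^m$. Hence
\[G=\SL_2(\mathbb F_5)^m\times G_1,\quad\text{with }G_1\text{ solvable.}\]
A member of $\Phi^*$ either comes from $G_1$, or is the product of a character of degree two of one factor $\SL_2(\mathbb F_5)$ with a character of $G_1$ of order at most two.

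Let $H_1$ be the subgroup generated by the $2$-elements of $G_1$, and put $H=Q_{20}^m\times H_1$. Here $Q_{20}$ is the normalizer of a Sylow $5$-subgroup. By hypothesis, the image of $H_1$ in each of our representations is dicyclic or of order at most two. So $H$ is supersolvable, and the characters in $\Phi^*$ remain irreducible on it. The two characters of degree two of $\SL_2(\mathbb F_5)$ differ on $Q_{20}$. Two characters from $G_1$ which agree on $H_1$ differ by a linear character of the group $G_1/H_1$ of odd order, and it is trivial by comparing determinants. Characters of order at most two are also separated by $H_1$. Thus Lemma~\ref{subgroup} applies to $H$.
\end{proof}

For part (a), we need Shafarevich's theorem in the following form.

\begin{lem}\label{shaf}
Let $M/K$ be a finite Galois extension whose group acts on a finite nilpotent group $P$, and let $S$ be a finite set of places. Then there is a cocycle $\Omega\to P$ which maps $\Omega_M$ onto $P$, is a coboundary at all $v\in S$, and is ramified outside $S$ only at places that split in $M$.
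\end{lem}
\begin{proof}
We may assume that $P$ is a $p$-group. Enlarge $M$ and $S$ so that $S$ consists of the archimedean places and the primes ramified in $M$, and contains those above $p$. Put $\Delta=\Gal(M/K)$. Apply \cite[Theorem 9.6.7]{NSW} to a truncated free pro-$p$ operator group for $\Delta$, of large rank, which maps onto $P$. It gives a proper solution of the split embedding problem in which the places above $S$ split over $M$, and in which all other ramified primes split in $M$.

At $v\in S$, the corresponding cocycle is inflated from the decomposition group $\Delta_v$. We make it a coboundary one layer of the filtration at a time. At each layer, the obstruction is a class in the first cohomology of $\Delta$ with values in that layer tensored with $\bigoplus_{v\in S}\mathbb F_p[\Delta/\Delta_v]$. By the shrinking lemma \cite[Proposition 6]{SW}, it is killed by a surjection onto an operator group of any prescribed rank, provided that the initial rank is large enough.
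\end{proof}

\begin{proof}[Proof of Theorem~\ref{free} (a)]
By hypothesis, $G/R$ embeds in a product of dicyclic groups, so it is supersolvable. Put $U_0=G$. Suppose that $R\cap U_i$ is not contained in the Frattini subgroup of $U_i$. By Gasch\"utz's theorem, neither is its Fitting subgroup $P_i$. So $U_i=P_iU_{i+1}$ for some proper subgroup $U_{i+1}$ of $U_i$. This process stops at a supersolvable subgroup $H$ which maps onto $G/R$. By Lemma~\ref{subgroup}, we have $X\simeq\cO_\rho$ for a tame $\rho$ with image $H$.

Now suppose that $X\simeq\cO_\rho$, with $\rho$ tame and of image $U_{i+1}$. Take $N=P_i$ in Section~\ref{twists}. For any $W$, the group $\widetilde N$ is nilpotent. By Lemmas~\ref{shaf} and~\ref{product}, there is an $(N,S)$-twist with $\Nrd(y)\in W$ whose result $\rho'$ has image $U_i$.

The reduced norm of $y$ in $A(G,\rho)$ is the image of $\Nrd(y)$ under a homomorphism of tori. Since $N\subset R$, each definite component of $y$ in $A(G,\rho)$ is central, and equals the component of $\Nrd(y)$ at the trivial character. Let $V$ be as in the proof of Theorem~\ref{main}. For $W$ small enough, (\ref{HSM}) and (\ref{SA}) give $y\in V\cdot A(G,\rho)^\times$. Hence $\cO_{\rho'}\simeq\cO_\rho\simeq X$.

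By descending induction on $i$, we obtain a tame field extension with group $G$ and ring of integers $X$. If $H=G$, then there are infinitely many by Theorem~\ref{main}. Otherwise, the field $M$ in the last twist may be taken arbitrarily large, and the resulting extension is not contained in it. So infinitely many fields arise in this case too.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A. Agboola and L. R. McCulloh, \emph{On the relative Galois module structure of rings of integers in tame extensions}, Algebra Number Theory 12 (2018), 1823--1886.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{C1} J. Cougnard, \emph{Un anneau d'entiers stablement libre et non libre}, Experiment. Math. 3 (1994), 129--136.

\bibitem{C2} J. Cougnard, \emph{Anneaux d'entiers stablement libres sur $\bZ[H_8\times C_2]$}, J. Th\'eor. Nombres Bordeaux 10 (1998), 163--201.

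\bibitem{CR} C. W. Curtis and I. Reiner, \emph{Methods of representation theory, Vol. II}, Wiley, 1987.

\bibitem{EL1} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. 181 (2015), 993--1031.

\bibitem{EL2} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, arXiv:2307.04163.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 471--542.

\bibitem{Harari} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994), 221--260.

\bibitem{HW} Y. Harpaz and O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020), 775--805.

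\bibitem{Lin1} E. Lindenstrauss, \emph{Adelic dynamics and arithmetic quantum unique ergodicity}, Current Developments in Mathematics 2004, International Press, 2006, 111--139.

\bibitem{Lin2} E. Lindenstrauss, \emph{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, arXiv:2101.11114.

\bibitem{McCulloh} L. R. McCulloh, \emph{Galois module structure of abelian extensions}, J. Reine Angew. Math. 375/376 (1987), 259--306.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{SW} A. Schmidt and K. Wingberg, \emph{\v{S}afarevi\v{c}'s theorem on solvable groups as Galois groups}, arXiv:math/9809211.

\bibitem{Serre} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic Number Fields (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem{Swan} R. G. Swan, \emph{Projective modules over binary polyhedral groups}, J. Reine Angew. Math. 342 (1983), 66--172.

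\bibitem{Taylor} M. J. Taylor, \emph{On Fr\"ohlich's conjecture for rings of integers of tame extensions}, Invent. Math. 63 (1981), 41--79.

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An explicit bound for the least prime ideal in the Chebotarev density theorem}, Algebra Number Theory 11 (2017), 1135--1197.

\bibitem{Tsang} C. Tsang, \emph{On the self-duality of rings of integers in tame and abelian extensions}, arXiv preprint, 2017.

\end{thebibliography}

\end{document}
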